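\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\wt}{\mathfrak{w}_n}
\DeclareMathOperator{\Van}{Van}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title[Universality at Exponentially Small Scales]{Random Matrix Products: Universality at Exponentially Small Scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a local limit theorem for the eigenvalues of a product of $M$ independent $n\times n$ iid random matrices with real or complex subgaussian entries, where $M$ is fixed. In the spectral bulk, every correlation measure agrees with that of a product of Gaussian matrices down to the scale $e^{-cn}$, with an error that carries the full level repulsion factor. Only two moments have to match, the entries may be discrete, and the scale is optimal up to the value of $c$.

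This removes the four moment hypothesis from the local universality theorems of Kopel, O'Rourke and Vu. At small scales the result is new even for $M=1$. It shows, for example, that a random sign matrix has at least $k$ eigenvalues within distance $\rho$ of a given non-real bulk point with probability $(1+o(1))\rho^{k(k+1)}/(1!\,2!\cdots k!)$ whenever $e^{-cn}\le\rho=o(1)$.

Statistics on these scales are far too rough for the usual swapping arguments. Our key estimate says that their expectations are nevertheless smooth: each derivative in a matrix entry gains a factor $n^{-1/2+o(1)}$ relative to the expectation itself.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Ginibre \cite{Gin} computed the eigenvalue correlations of a matrix with independent Gaussian entries in 1965. A large part of non-Hermitian random matrix theory asks how much of his answer survives when the entries are not Gaussian. Throughout, $\F$ is $\R$ or $\C$, and $\beta=\dim_\R\F$.

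\begin{definition}\label{def:iid}
A random variable $\xi$ is \emph{$K$-subgaussian} if $\E e^{|\xi|^2/K^2}\le2$. An \emph{iid random matrix} over $\F$ is an $n\times n$ matrix of independent copies of a $K$-subgaussian $\F$-valued variable with mean zero and variance one. If $\F=\C$, its real and imaginary parts are required to be independent with equal variances.
\end{definition}

The law of an entry is the \emph{atom distribution}. It may be discrete, and the random sign matrix is the example to keep in mind. We study the product
\[
P=n^{-M/2}X^{(1)}\cdots X^{(M)}
\]
of a fixed number of independent iid random matrices over $\F$, whose atom distributions may differ. We write $\E_G$ for the expectation when all the factors are Gaussian.

The eigenvalues of $P$ have limiting density $(M\pi)^{-1}|z|^{2/M-2}$ on the unit disc \cite{GT,OS}, and Nemish \cite{Nem} proved the corresponding local law. Neighboring eigenvalues are at distance of order $n^{-1/2}$. For Gaussian factors the correlation functions are explicit determinants or Pfaffians \cite{AB,BS,FI,IK,LW}. Tao and Vu \cite{TV} showed, for $M=1$, that the local correlations depend only on the first four moments of the entries. Kopel, O'Rourke and Vu \cite{KOV} proved this for all $M$, and their least singular value estimate was simplified and extended in \cite{CJP}. For $M=1$ the moment matching hypothesis has since been removed, at the edge by Cipolloni, Erd\H{o}s and Schr\"oder \cite{CES}, and in the bulk by Maltsev and Osman \cite{MO}, Osman \cite{Osm}, and Dubova and Yang \cite{DY}. We know of no published result that removes it for $M\ge2$.

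These universality theorems concern test functions that are smooth on the scale $n^{-1/2}$, or a slightly smaller one, and their errors are additive. They do not determine, even up to a constant factor, the probability of finding an eigenvalue in a disc of radius $n^{-10}$, or two eigenvalues in a disc of radius $n^{-1}$. For discrete entries, what is known on such scales comes from Littlewood--Offord theory and consists of upper bounds; see \cite{Ge,Han,Luh,LO,RV1}. The exception is the least singular value of a single matrix, for which Sah, Sahasrabudhe and Sawhney \cite{SSS} proved universality with relative error $o(1)$ down to exponentially small scales (see also \cite{Gong,HC}). Our main result is a theorem of this kind for all the eigenvalue correlations of $P$.

To treat both fields at once, we fix a type of \emph{configuration}. If $\F=\C$, a configuration is a point $\lambda\in\C^k$, and $\hat\lambda=\lambda$. If $\F=\R$, it is a point $\lambda\in\R^r\times\C_+^l$, where $\C_+$ is the open upper half plane. In this case $k=r+2l$, and $\hat\lambda\in\C^k$ lists the coordinates of $\lambda$ together with the conjugates of the non-real ones. Let $\mathcal S_n[\varphi]$ be the sum of $\varphi$ over all configurations formed by eigenvalues of $P$ with distinct indices. Thus $\varphi\mapsto\E\mathcal S_n[\varphi]$ is the correlation measure. Its natural size, level repulsion included, is given by the weight
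\[
\wt(\lambda)=n^{\beta k/2}\prod_{1\le i<j\le k}\min\big(1,\sqrt n\,|\hat\lambda_i-\hat\lambda_j|\big)^\beta .
\]
For small $\tau>0$, put $\Omega_\tau=\{\tau<|z|<1-\tau\}$ if $M\ge2$, and $\Omega_\tau=\{\tau<|z|<1/\tau\}$ if $M=1$. Write $\|\varphi\|_{\Lip}=\|\varphi\|_\infty+\Lip(\varphi)$.

\begin{theorem}\label{thm:main}
Fix $M$, $K$, $\tau$ and a type of configuration. There is $c>0$ such that the following holds for all large $n$. If $\varphi\ge0$ is a Lipschitz function of a configuration which vanishes unless all the points lie in $\Omega_\tau$, then
\begin{equation}\label{eq:main}
\big|\E\mathcal S_n[\varphi]-\E_G\mathcal S_n[\varphi]\big|\le n^{-c}\int\varphi\,\wt\,d\lambda+e^{-cn}\|\varphi\|_{\Lip}.
\end{equation}
Moreover, for every fixed $\epsilon>0$, and with $c$ depending also on $\epsilon$,
\begin{equation}\label{eq:upper}
\E\mathcal S_n[\varphi]\le n^{\epsilon}\int\varphi\,\wt\,d\lambda+e^{-cn}\|\varphi\|_{\Lip}.
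\end{equation}
\end{theorem}

We make three remarks. First, $\varphi$ may depend on $n$. Taking it smooth on the scale $n^{-1/2}$ gives bulk universality with a polynomial rate and no moment matching, for real as well as non-real eigenvalues. But $\varphi$ may just as well vary on the scale $e^{-c'n}$. For instance, \eqref{eq:upper} shows that a repeated eigenvalue in $\Omega_\tau$ has exponentially small probability.

Second, the exponential term is necessary. Suppose that the atom variables take each integer value $j$ with probability at least $ce^{-Cj^2}$, and let $j=\lfloor\sqrt n/2\rfloor$. With probability at least $e^{-C'n}$ the first column of every factor is $je_1$, and then $(j/\sqrt n)^M$ is an eigenvalue. So the correlation measures can have atoms of exponentially small mass in the bulk.

Third, the origin is not covered. The edge is covered only for $M=1$, because the local law that we quote for products is restricted to the bulk.

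Where the Gaussian limit is known, the theorem takes an explicit form.

\begin{corollary}\label{cor:llt}
Fix $k$ and $z_0$ with $0<|z_0|<1$. Assume either that $\F=\C$, or that $\F=\R$, $M=1$ and $z_0\notin\R$. Rescale the eigenvalues $\lambda_j$ of $P$ as
\[
w_j=(n/M)^{1/2}|z_0|^{1/M-1}(\lambda_j-z_0).
\]
There is $c>0$ such that, uniformly over discs $B_1,\dots,B_k$ of radii at least $e^{-cn}$ inside a fixed bounded set,
\begin{multline*}
\E\,\#\{j_1,\dots,j_k\text{ distinct}:\ w_{j_i}\in B_i\text{ for all }i\}\\
=(1+o(1))\int_{B_1\times\dots\times B_k}\det\Big(\frac1\pi e^{u_i\bar u_j-|u_i|^2/2-|u_j|^2/2}\Big)_{i,j=1}^k\,du .
\end{multline*}
In particular, if $e^{-cn}\le\rho=o(1)$, then
\[
\Prob\{|w_j|<\rho\text{ for at least $k$ indices }j\}=(1+o(1))\frac{\rho^{k(k+1)}}{1!\,2!\cdots k!}.
\]
\end{corollary}

As in \cite{BJW,KOV}, we work with the \emph{linearization}
\[
Y=\frac1{\sqrt n}\begin{pmatrix}0&X^{(1)}&&\\&\ddots&\ddots&\\&&0&X^{(M-1)}\\X^{(M)}&&&0\end{pmatrix},
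\]
where $Y=P$ if $M=1$. If $\chi$ is the characteristic polynomial of $P$, then $\det(t-Y)=\chi(t^M)$. Along the way we obtain the following bound for the least singular value $\sigma_1$. The estimates of \cite{KOV,CJP} have a polynomially small failure probability, which would not be enough here.

\begin{theorem}\label{thm:lsv}
For $\tau\le|z|\le1/\tau$ and every $s\ge0$,
\[
\Prob\{\sigma_1(Y-z)\le s/n\}\le Cs^\beta+Ce^{-cn},
\]
where $C,c>0$ depend only on $M$, $K$ and $\tau$.
\end{theorem}

Here is the idea of the proof of Theorem \ref{thm:main}. We regard a set of $k$ eigenvalues as a monic divisor $p$ of $\chi$. In the coefficients of $p$ the Vandermonde factor disappears, and the Kac--Rice density of divisors depends only on $\chi$ modulo $p^2$. This residue depends on a row of $Y$ through a bounded number of linear forms. We show that these forms have no arithmetic structure, so that they behave as if they had a smooth joint density. This allows us to make a few rows and columns Gaussian at the cost of a constant factor, and the resulting rotation invariance shows that the forms are delocalized. The outcome is the derivative bound of Proposition \ref{prop:der}, with which entries can be swapped with a relative error. Symmetry then removes the third moment. It also reduces the effect of the fourth moment to two differential operators that are invariant under all similarity transformations, and hence act on the eigenvalues alone.

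Several ingredients are borrowed. Section \ref{sec:kernel} adapts the compressibility and least common denominator arguments of Rudelson and Vershynin \cite{RV1,RV2}, and the idea of proving delocalization by comparing one coordinate with several others is also theirs \cite{RV3}. Replacing a row by a Gaussian one at exponentially small scales is the central idea of \cite{SSS}. Passing through an ensemble with a small Gaussian component goes back to \cite{EPRSY}. The partial Schur decomposition is from \cite{EKS,Ede}, and was applied to such ensembles in \cite{MO}. Formula \eqref{eq:radial} is the classical radial part of the Casimir operator of the general linear group.

Section \ref{sec:not} fixes notation. In Section \ref{sec:kernel} we analyze the linear forms and prove Theorem \ref{thm:lsv}. Section \ref{sec:der} contains the derivative bound, and Section \ref{sec:two} the swapping argument. Section \ref{sec:div} shows that a small Gaussian component makes the correlation functions regular. Theorem \ref{thm:main} and Corollary \ref{cor:llt} are deduced in Section \ref{sec:proof}.

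\section{Notations}\label{sec:not}

The constants $C,c>0$ depend only on fixed parameters, and $n$ is large. An event has \emph{exponential probability} if it fails with probability at most $e^{-cn}$, and \emph{overwhelming probability} if it fails with probability $O(n^{-D})$ for every $D$. We write $\|\cdot\|$ for the Euclidean and operator norms, and $\sqrt{-1}$ for the imaginary unit. A standard Gaussian variable over $\F$ has $\E|g|^2=1$. We put $\Van(\lambda)=\prod_{i<j}|\hat\lambda_i-\hat\lambda_j|$.

Let $N=Mn$ and $X=\sqrt n\,Y$. The \emph{entries} of $X$ are the entries of the factors. The index set $[N]$ consists of $M$ blocks, and each row of $X$ is supported on one block. A subspace of $\F^N$ is \emph{graded} if it is spanned by vectors supported on single blocks. The polynomial $\chi$ is unchanged if we conjugate $Y$ by a block diagonal matrix, permute the factors cyclically, or transpose $Y$. After relabeling the blocks, $Y^T$ is again a linearization.

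Until Section \ref{sec:proof} we add an exponentially small Gaussian to every entry. We also need to modify a few rows, columns and entries.

\begin{definition}\label{def:adm}
Let $\delta=e^{-\kappa n}$. We call $X$ \emph{row admissible} if $X=X^\circ+\delta G$, where $G$ has independent standard Gaussian entries and is independent of $X^\circ$, and:
\begin{enumerate}
\item the entries of $X^\circ$ are independent and $K$-subgaussian;
\item all but at most $K$ of them have mean zero and, as vectors in $\R^\beta$, covariance at least $I/K$;
\item in each row of $X^\circ$, all but at most $K$ entries have the same law.
\end{enumerate}
We call $X$ \emph{admissible} if \textup{(3)} also holds for the columns.
\end{definition}

For such ensembles $\|Y\|\le C$ with exponential probability. Since $X$ has a density, almost surely the factors are invertible, $\chi$ has simple roots, and $Y$ shares no eigenvalue with a proper principal submatrix. Indeed, these conditions say that certain polynomials in the entries do not vanish, and they hold when $Y$ is the permutation matrix of an $N$-cycle.

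Let $\mathcal P_k\subset\F^k$ be the open set of monic polynomials of degree $k$ over $\F$ with all roots in $\{\tau<|z|<1/\tau\}$. Lebesgue measure $dp$ on the coefficients is a constant multiple of $\Van(\lambda)^\beta d\lambda$ for each type of configuration. For a bounded Borel function $\psi\ge0$ on $\mathcal P_k$, put
\[
F_\psi=\sum_{p\in\mathcal P_k,\ p\mid\chi}\psi(p),\qquad \Err(\psi)=n^{-D}\int\psi\,dp+e^{-cn}\|\psi\|_\infty .
\]
Note that $F_\psi\le n^k\|\psi\|_\infty$. An inequality $|\mu(\psi)|\le\mu'(\psi)+a\|\psi\|_\infty$ between finite measures extends from continuous compactly supported $\psi\ge0$ to all bounded Borel $\psi\ge0$. We use this without comment.

Statements involving $\epsilon$ and $D$ hold for all fixed $\epsilon,D>0$, provided that $\kappa>0$ is small enough in terms of the fixed parameters. In particular, fixed powers of $n$ can be absorbed into $\Err(\psi)$. The constant $K$ may increase from one ensemble to the next. Only finitely many values of the parameters are used, so a single $\kappa$ serves throughout.

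\section{Generalized Kernels and the Smallest Singular Value}\label{sec:kernel}

\subsection{Preliminary Definitions}

In this section $X$ is row admissible, and $J\subset[N]$ is nonempty with $|J|\le K$. Let $Y'=Y_{J^cJ^c}$. Let $V(t)$ be the $N\times|J|$ matrix whose rows in $J$ form the identity and whose other rows form $(t-Y')^{-1}Y_{J^cJ}$. The rows of $(t-Y)V(t)$ outside $J$ vanish, and those in $J$ form the Schur complement $\Sigma_J(t)$:
\begin{equation}\label{eq:schur}
\Sigma_J(t)=t-Y_{J,[N]}V(t),\qquad \chi(t^M)=\det(t-Y')\det\Sigma_J(t).
\end{equation}

For $p\in\mathcal P_k$ put $q(t)=p(t^M)^2$, which has degree $m=2kM$. Let $\mathcal U_J$ be the set of $p\in\mathcal P_k$ for which $q(Y')$ is invertible. It is open and of full measure, and almost surely it contains all the divisors of $\chi$ in $\mathcal P_k$. For $p\in\mathcal U_J$ the entries of $V(t)$ can be reduced modulo $q$. Given linear functionals $\Lambda=(\Lambda_a)_{a\in J}$ on $\F[t]/(q)$, put
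\[
v(\Lambda)=\sum_{a\in J}\Lambda_a\big(V(t)e_a\big)\in\F^N .
\]
These vectors form the \emph{generalized kernel} $S_J(p)$. It has three basic properties.

\begin{itemize}
\item[(a)] It depends only on the rows outside $J$, has dimension at most $m|J|$, and is graded. For the last claim, write $(t-Y')^{-1}=(t^M-Y'^M)^{-1}\sum_{i<M}t^{M-1-i}Y'^i$, and note that $Y'^M$ is block diagonal and that reduction modulo $q$ preserves exponents modulo $M$.
\item[(b)] Given the rows outside $J$, the residues $\Sigma_J\bmod q$ and $\chi\bmod p^2$ depend on the rows in $J$ only through their restrictions, as linear forms, to $S_J(p)$.
\item[(c)] Put $(t\Lambda)_a(f)=\Lambda_a(tf)$. Then $Yv(\Lambda)-v(t\Lambda)$ is supported on $J$. Iterating and using $q\Lambda=0$, we get
\[
q(Y)S_J(p)\subset\mathcal K:=\operatorname{span}\{Y^ie_a:\ a\in J,\ 0\le i<m\}.
\]
\end{itemize}

\subsection{The Compressible Case}

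Call $v\ne0$ \emph{spread} if at least $cn$ coordinates of $v/\|v\|$ have modulus between $c/\sqrt n$ and $C/\sqrt n$. The constants are those supplied by the next lemma, in which $m\ge1$ is any fixed integer and $J$ may be empty.

\begin{lemma}\label{lem:comp}
With exponential probability the following holds for all monic $q\in\C[t]$ of degree $m$ with coefficients bounded by a given constant. Every unit vector $v\in\C^N$ with $\dist(q(Y)v,\mathcal K)\le c$ is spread.
\end{lemma}

\begin{proof}
Let $O$ be the off-diagonal part of $Y^*Y$. Fix $\eta>0$ and unit vectors $u,v$, and let $Q$ be either
\[
\langle Y^iu,Y^{i'}v\rangle\quad(0\le i,i'\le m,\ i\ne i')\qquad\text{or}\qquad\langle Y^iv,OY^iv\rangle\quad(0\le i<m).
\]
We claim that $|Q|\le\eta$ with exponential probability. The exceptional entries in Definition \ref{def:adm}(2) change $Y$ by an arbitrarily small constant in norm with exponential probability, so we may set them to zero.

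Let $\zeta=|g|-\E|g|$ with $g$ a real Gaussian. Then $\E\zeta^s\ge(c\sqrt s)^s$ for all integers $s\ge2$. For odd $s$, write $\E\zeta^s=\E\zeta(\zeta^{s-1}-(\E|g|)^{s-1})$ and pair the values $\pm x$; the range $|x|\le\E|g|$ contributes a nonnegative amount. So every mixed moment of an entry and its conjugate is bounded in modulus by the moment of $C\zeta$ of the same order. Expanding, we get $\E|Q|^{2s}\le\E\tilde Q^{2s}$. Here $\tilde Q$ is formed from the coordinatewise moduli of $u,v$ and from an $N\times N$ matrix $\tilde Y$ of independent copies of $C\zeta/\sqrt n$.

As a function of the underlying Gaussians, $\tilde Q$ has gradient at most $Cn^{-1/2}(1+\|\tilde Y\|)^{2m}$. The Gaussian Poincar\'e inequality in $L^{2s}$ gives $\|\tilde Q-\E\tilde Q\|_{L^{2s}}\le C\sqrt{s/n}$ for $s\le n$.

The mean $\E\tilde Q$ is a sum over walks of some length $\ell\ge1$. Each walk has a leg of steps along $\tilde Y$ and a leg of steps along $\tilde Y^T$, and uses each of its entries at least twice. We have $\sum_a|u_av_a|\le1$ and $\sum_{a,b}|u_av_b|\le N$, so the walks with $d$ distinct vertices contribute $O(n^{d-1-\ell/2})$. Always $d\le\ell/2+1$. In case of equality the walk is a closed walk on a tree, and it crosses each edge twice using the same entry. It can then turn back only at the junction of the two legs, so it does turn back there and the legs have equal length. Both forms of $Q$ exclude this. Hence $\E\tilde Q=O(n^{-1/2})$, and Markov's inequality with $s=\lfloor c\eta^2n\rfloor$ proves the claim.

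With exponential probability all columns of $Y$ have norm at least $c$. Then the claim gives $\|Y^{i+1}v\|^2\ge c\|Y^iv\|^2-\eta$. So $\|Y^iv\|\ge c$ for $i\le m$, with $c$ independent of the small number $\eta$. Apply this also to a finite net of the unit sphere of $\C^J$, and use the claim for the cross terms. We obtain $\|\sum_{i<m}Y^iu_i\|^2\ge c\sum\|u_i\|^2$ for all $u_i\in\C^J$. Therefore, if $w\in\mathcal K$ and $\|q(Y)v-w\|\le1$, then $w$ has bounded coefficients, and
\[
\langle q(Y)v-w,Y^mv\rangle=\|Y^mv\|^2+O(\eta).
\]
For small $\eta$ it follows that $\dist(q(Y)v,\mathcal K)\ge c$ for all $q$.

This holds with exponential probability for each fixed $v$. The unit vectors within distance $b$ of a vector with at most $b'N$ nonzero coordinates have a $4b$-net of size $(C/bb')^{2b'N}$. Choosing first $b$ and then $b'$ small, we obtain the lower bound for all these vectors at once. All other unit vectors are spread, by \cite[Lemma 3.4]{RV1}.
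\end{proof}

\begin{lemma}\label{lem:T}
Suppose that $\|Y_{J^c,[N]}\|\le C$ and that all nonzero vectors of $S_J(p)$ are spread. Then $\Lambda\mapsto v(\Lambda)$ is injective. The operator $Tv(\Lambda)=v(t\Lambda)$ on $S_J(p)$ permutes the blocks as $Y$ does, and $\|T\|+\|T^{-1}\|\le C$.
\end{lemma}

\begin{proof}
A spread vector satisfies $\|v\|\le C\|v_{J^c}\|$, so (c) gives $\|v(t\Lambda)\|\le C\|v(\Lambda)\|$. Hence $T$ is well defined and bounded, and by (a) and (c) it moves the blocks as $Y$ does. If $v(\Lambda)=0$, then $v(t^i\Lambda)=0$ for all $i$, and the coordinate $a\in J$ of this vector is $\Lambda_a(t^i)$. Finally, $q(T)=0$ and $|q(0)|\ge c$.
\end{proof}

\subsection{The Incompressible Case}

Let $\mathcal L$ be the set of real linear maps $L:\F\to\R^\beta$ with $\|L\|,\|L^{-1}\|\le C$, where $C$ is large in terms of $K$. We apply them to vectors coordinatewise, and put
\[
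d(v)=\min_{L\in\mathcal L}\dist(Lv,\mathbb Z^{\beta N}).
\]
Let $x$ be a row of $X$ or $X^\circ$, possibly with at most $K$ entries deleted, and let $v$ be supported on the same block as $x$. Then
\begin{equation}\label{eq:char}
\big|\E e^{\sqrt{-1}\re(xv)}\big|\le Ce^{-c\,d(v)^2}.
\end{equation}
To see this, let $\xi$ have the common law of the row, and let $\tilde\xi_1,\tilde\xi_2$ be independent copies of its symmetrization. By the Paley--Zygmund inequality, the map $Lw=(\re(\tilde\xi_iw)/2\pi)_{i\le\beta}$ lies in $\mathcal L$ with probability at least $c$. Also
\[
\big|\E e^{\sqrt{-1}\re(\xi w)}\big|^2=\E\cos\re(\tilde\xi_1w)\le\exp\big(-c\,\E\dist(Lw,\mathbb Z^\beta)^2\big).
\]
Multiply over the coordinates; the $O(1)$ exceptional ones cost a constant factor.

There is $c_0>0$ such that $d(v)\ge c\|v\|$ for all spread $v$ with $\|v\|\le c_0\sqrt n$. Given a small constant $\nu\le c_0$, call $v$ \emph{resonant} if it is supported on one block, $\|v\|\ge c_0\sqrt n$ and $d(v)\le\nu\sqrt n$. Let $\mathcal G_J$ be the event that $\|Y_{J^c,[N]}\|\le C$ and that, for every $p\in\mathcal U_J$, all nonzero vectors of $S_J(p)$ are spread and none of norm at most $e^{c_1n}$ is resonant. This event is determined by the rows outside $J$.

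\begin{proposition}\label{prop:good}
For suitable $\nu,c_1>0$, the event $\mathcal G_J$ has exponential probability. The constants do not depend on $\kappa$.
\end{proposition}

\begin{proof}
By (c) and Lemma \ref{lem:comp}, only resonant vectors remain to be excluded. Suppose that the least norm of a resonant vector in some $S_J(p)$ lies in $[R,2R]$, where $R$ is one of $O(n)$ dyadic values between $c_0\sqrt n$ and $e^{c_1n}$. Put $\rho=\nu\sqrt n/R\le1$ and $d=m|J|$. Let $W$ be an $N\times d$ orthonormal frame of $S_J(p)$, with each column supported on one block and the first column parallel to a shortest resonant vector. By Lemma \ref{lem:T}, the rows of $YW-WT$ outside $J$ vanish for a $d\times d$ matrix $T$ with $\|T\|\le C$. In the rest of the proof, $C$ does not depend on $\nu$.

The first column of $W$ is within $C\rho$ of $L^{-1}h/s$, where $L\in\mathcal L$, $s\in[R,2R]$, and $h\in\mathbb Z^{\beta n}$ has norm at most $CR$. There are at most $(CR/\sqrt n)^{\beta n}=(C\nu/\rho)^{\beta n}$ such $h$. Discretize $L$, $s$, $T$ and the other columns of $W$. We find that the set of all possible pairs $(W,T)$ contains a $C\rho$-net of size at most
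\[
\rho^{-C}(C\nu/\rho)^{\beta n}(C/\rho)^{\beta(d-1)n}.
\]

Fix $(W,T)$ in the net. Let $x_a$ be row $a$ of $X$, and let $d_a$ be the number of columns of $W$ on the block supporting $x_a$. Then $\sum_{a\notin J}d_a\ge d(n-|J|)$. The span of $W$ has no resonant vector shorter than $R$. So by \eqref{eq:char} the characteristic function of $x_aW\in\F^{d_a}$ is at most $Ce^{-c\|\theta\|^2}+Ce^{-c\nu^2n}$ for $\|\theta\|<R$. Fourier inversion gives, for every $b$,
\[
\E e^{-\|x_aW-b\|^2/\rho^2}\le C\rho^{\beta d_a}+Ce^{-c\nu^2n}\le C\rho^{\beta d_a},
\]
provided that $c_1$ is small in terms of $\nu$. By independence and Markov's inequality,
\[
\Prob\Big\{\sum_{a\notin J}\|x_aW-\sqrt n\,(WT)_a\|^2\le C\rho^2n\Big\}\le C^n\rho^{\beta d(n-|J|)}.
\]
The event under consideration implies this one for some point of the net. Its probability is therefore at most $(C\nu)^{\beta n}\rho^{-C}$. Choose first $\nu$ and then $c_1$ small.
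\end{proof}

\begin{lemma}\label{lem:dens}
Fix $s\ge0$. Condition on rows outside $J$ for which $\mathcal G_J$ holds, and let $p\in\mathcal U_J$. Let $x$ be a row of $X$ with index in $J$, possibly with its entries in the columns $J$ deleted. Let $W$ be an orthonormal frame for the part of $S_J(p)$ on the block supporting $x$. Then $xW$ has a smooth density $h$, and
\begin{equation}\label{eq:dom}
\|\nabla^ih(y)\|\le Ce^{-c\|y\|^2}\qquad(0\le i\le s).
\end{equation}
Here $c$ depends only on $s$, the dimension and the subgaussian constant of $x$. If the columns $J$ are deleted and the rows of $W$ satisfy $\|W_j\|\le n^{-1/4}$ for $j\notin J$, then also
\begin{equation}\label{eq:rel}
(1+\|y\|)^s\|\nabla^ih(y)\|\le n^\epsilon h(y)+n^{-D}e^{-c\|y\|^2}\qquad(0\le i\le s).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:char} and the presence of $\delta G$, the characteristic function of $xW$ is at most
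\[
Ce^{-c\|\theta\|^2}+C\big(e^{-cn}+\mathbf 1\{\|\theta\|>e^{c_1n}\}\big)e^{-c\delta^2\|\theta\|^2}.
\]
For small $\kappa$, the integral of the second term against $(1+\|\theta\|)^{s+1}$ is exponentially small. So $\|h\|_{C^{s+1}}\le C$. Since $xW$ is subgaussian, the integral of $h$ over the unit ball at $y$ is at most $Ce^{-c\|y\|^2}$. Interpolating between $L^1$ and $C^{s+1}$ on that ball gives \eqref{eq:dom}.

The mean of $xW$ is bounded, and its covariance lies between $cI$ and $CI$ because the vectors in the span of $W$ are spread. Under the extra hypothesis, its cumulants of order $i\ge3$ are $O(n^{-(i-2)/4})$. Expand the logarithm of the characteristic function to high order on $\|\theta\|\le\log n$, and use the bound above elsewhere. This gives the Edgeworth expansion
\[
h=h_0(1+Q)+O(n^{-3D})\quad\text{in }C^s,
\]
where $h_0$ is the Gaussian density with the same mean and covariance, and $Q$ is a polynomial of bounded degree with coefficients $O(n^{-1/4})$. So for $\|y\|\le\log n$ the left side of \eqref{eq:rel} is at most $n^\epsilon h(y)+n^{-5D/2}$. Taking the geometric mean of the last term with \eqref{eq:dom} gives \eqref{eq:rel}. For $\|y\|>\log n$, the bound \eqref{eq:dom} suffices.
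\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lsv}]
Adding $\delta G$ changes $\sigma_1$ by $O(\delta)$ with exponential probability, so we may assume that $X$ is admissible. Let $J=\{a\}$, and let $p$ be the minimal polynomial of $z^M$ over $\F$. After decreasing $\tau$, almost surely $p\in\mathcal U_J$. The vector $v=V(z)$ lies in the complex span of $S_J(p)$, and $Tv=zv$. On $\mathcal G_J$, Lemma \ref{lem:T} shows that the $M$ blocks of $v$ have comparable norms.

The distance $d_a$ from row $a$ of $Y-z$ to the span of the other rows equals $|n^{-1/2}x_av-zv_a|/\|v\|$. Apply \eqref{eq:dom}, using the larger of the real and imaginary parts of the relevant block of $v$ if $\F=\R$. We get $\Prob\{d_a\le s/\sqrt n\}\le Cs^\beta+e^{-cn}$.

We may assume $s\le1$. By Lemma \ref{lem:comp} for $Y^T$, with $m=1$ and $J$ empty, we may also assume that a unit vector $u$ with $\|(Y^T-z)u\|\le s/n$ is spread. Since $|u_a|d_a\le s/n$, at least $cn$ indices then have $d_a\le Cs/\sqrt n$. Markov's inequality finishes the proof, as in \cite[Lemma 3.5]{RV1}.
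\end{proof}

\section{Derivatives of Rough Statistics}\label{sec:der}

For a multi-index $\alpha$ in the real coordinates of the entries, we write $\E\,\partial^\alpha F$ for the derivative of $s\mapsto\E F(X+s)$ at $s=0$. Because of the term $\delta G$, this makes sense for every bounded Borel function $F$. More generally, derivatives under an expectation are understood as distributions. The goal of this section is the following estimate.

\begin{proposition}\label{prop:der}
If $X$ is admissible and $|\alpha|$ is bounded, then for every bounded Borel $\psi\ge0$,
\[
|\E\,\partial^\alpha F_\psi|\le n^{-|\alpha|/2+\epsilon}\,\E F_\psi+\Err(\psi).
\]
\end{proposition}

\subsection{Counting Divisors}

Let $\mathcal O\subset\mathcal P_k$ be open. We consider rational functions $f$ over $\F$, of degree at most $2n$, which have neither a pole nor a multiple zero at any root of any $p\in\mathcal O$. For $\psi$ vanishing outside $\mathcal O$, let $F_\psi(f)$ be the sum of $\psi(p)$ over all $p$ with $f\equiv0\pmod p$. We view $f\bmod p$ as a vector in $\F^k$. With $B_\eta$ the ball of radius $\eta$ in $\F^k$, put
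\[
\Phi_\eta(p,f)=\frac{\mathbf 1\{f\bmod p\in B_\eta\}}{\operatorname{vol}B_\eta}\,\Big|{\det}_\R\frac{\partial(f\bmod p)}{\partial p}\Big|.
\]

\begin{lemma}\label{lem:count}
\textup{(i)} $\Phi_\eta(p,f)$ depends on $f$ only through $f\bmod p^2$, and $\int_{\mathcal O}\Phi_\eta\,dp\le Cn^k$. For $\psi\in C_c(\mathcal O)$ we have $\int\psi\Phi_\eta\,dp\to F_\psi(f)$ as $\eta\to0$.

\textup{(ii)} Let $\mu$ be a finite signed measure and $\mu'$ a finite positive measure on such functions. Suppose that for every $p\in\mathcal O$ their images under $f\mapsto f\bmod p^2$ satisfy $|\mu_p|\le\mu'_p$. Then $|\int F_\psi\,d\mu|\le\int F_\psi\,d\mu'$ for all bounded Borel $\psi\ge0$ vanishing outside $\mathcal O$.
\end{lemma}

\begin{proof}
Write $f=f_0+pf_1$ with $f_0$ a polynomial of degree less than $k$. A variation $\dot p$ of $p$ changes $f_0$ by $-\dot pf_1\bmod p$, which is determined by $f\bmod p^2$. By the area formula, $\int\psi\Phi_\eta\,dp$ is the average of $F_\psi(f-b)$ over the polynomials $b\in B_\eta$. This gives the bound. It also gives the limit, because simple zeros move continuously, and for $\F=\R$ the real ones stay real. For (ii), Fubini's theorem gives $|\iint\psi\Phi_\eta\,d\mu\,dp|\le\iint\psi\Phi_\eta\,d\mu'\,dp$ for $\psi\in C_c(\mathcal O)$. Now let $\eta\to0$.
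\end{proof}

\subsection{A Polynomial Bound}\label{sec:apriori}

Suppose first that
\begin{equation}\label{eq:divisible}
X^{(1)}=Z+\sigma G',\qquad n^{-2}\le\sigma\le1,
\end{equation}
where $G'$ is a standard Gaussian matrix independent of $Z$ and of the other factors. Assume that all these matrices have norm $O(\sqrt n)$ with exponential probability. Write $P=n^{-1/2}X^{(1)}\Gamma$.

Divisors of degree $k$ correspond to $k$-dimensional invariant subspaces of $P$ in $\F^n$. For each such subspace, choose uniformly a unitary matrix $U=(W,W_\perp)$ over $\F$ whose first $k$ columns span it. Then
\[
U^*PU=\begin{pmatrix}\Theta&\Xi\\0&P_\perp\end{pmatrix}.
\]
Let $p_\Theta$ be the characteristic polynomial of $\Theta$. Moving the subspace changes the lower left block by the linear map $B\mapsto B\Theta-P_\perp B$. So Lebesgue measure in $P$ becomes a constant multiple of $|\det p_\Theta(P_\perp)|^\beta dU\,d\Theta\,d\Xi\,dP_\perp$, as in \cite{EKS,Ede}.

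Let $(\Gamma W)^+$ be the Moore--Penrose left inverse of $\Gamma W$. Replace the coordinate $\Xi$ by its translate $\Xi'=\Xi-\Theta(\Gamma W)^+\Gamma W_\perp$. Let $\omega$ collect $Z$, the other factors, $U$, $\Xi'$ and $P_\perp$. Then $n^{-1/2}(X^{(1)}-Z)=E_\omega+W\Theta(\Gamma W)^+$, where $E_\omega$ depends only on $\omega$. Hence the expected counting measure of the pairs $(\omega,\Theta)$ is $g_\omega(\Theta)\,d\omega\,d\Theta$ for some measure $d\omega$, where
\begin{equation}\label{eq:g}
g_\omega(\Theta)=\exp\Big(-\frac{\beta n}{2\sigma^2}\big\|E_\omega+W\Theta(\Gamma W)^+\big\|_{\mathrm{HS}}^2\Big)\,|\det p_\Theta(P_\perp)|^\beta .
\end{equation}
Its total mass is at most $n^k$.

Call $(\omega,\Theta)$ \emph{regular} if the norm bounds hold and $p_\Theta\in\mathcal P_k$. In this case $\Theta$ and $\Theta^{-1}$ are bounded. So is $(\Gamma W)^+$, since $n^{-1/2}X^{(1)}\Gamma W=W\Theta$. Within distance $2$ of $\Theta$, the exponential in \eqref{eq:g} therefore varies by a bounded factor on balls of radius $n^{-6}$. The determinant is a polynomial of degree at most $kn$ in $\Theta$. By Markov's inequality for the gradient of a polynomial, its modulus is at least half its maximum over such a ball on a fraction $cn^{-2\beta k^2}$ of the ball. Thus, for regular $(\omega,\Theta)$,
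\begin{equation}\label{eq:sup}
g_\omega(\Theta')\le Cn^{8\beta k^2}\int g_\omega\qquad\text{whenever }\|\Theta'-\Theta\|\le1 .
\end{equation}

We also use the following fact.
\begin{equation}\label{eq:push}
\parbox{0.8\textwidth}{The image under $\Theta\mapsto p_\Theta$ of Lebesgue measure on a bounded set of $k\times k$ matrices has bounded density.}
\end{equation}
Indeed, the eigenvalue density of a $k\times k$ Gaussian matrix is $\Van(\lambda)^\beta$ times a bounded function, by \cite{Gin} and \cite{Ede}.

\begin{proposition}\label{prop:apriori}
If $X$ is row admissible, then
\[
\E F_\psi\le Cn^{C_0}\int\psi\,dp+e^{-cn}\|\psi\|_\infty,\qquad C_0=k+8\beta k^2 .
\]
\end{proposition}

It matters below that $C_0$ does not depend on $K$.

\begin{proof}
Under \eqref{eq:divisible}, integrate \eqref{eq:sup} over $\omega$ and apply \eqref{eq:push}. The pairs for which the norm bounds fail have exponentially small mass.

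In general we replace the rows of $X^{(1)}$ one at a time. Let $x$ be row $a$, let $J=\{a\}$, and let $g$ be a standard Gaussian row. On $\mathcal G_J$, by \eqref{eq:dom} with $s=2$, the densities of $xW$ and $(x+n^{-2}g)W$ differ by at most $Cn^{-4}e^{-c\|y\|^2}$. So, after restriction to $S_J(p)$,
\[
\operatorname{law}(x)\le\operatorname{law}(x+n^{-2}g)+n^{-2}\operatorname{law}(K'g),
\]
where $K'\ge1$ depends only on $k$, $M$ and the subgaussian constant of $x$. By (b) and Lemma \ref{lem:count}, replacing the law of $x$ by the normalized right side costs a factor $1+n^{-2}$ and an additive error $e^{-cn}\|\psi\|_\infty$.

Conditionally on which of the two laws each earlier row has, the intermediate ensembles are row admissible with a uniform constant. So we can repeat the step $n$ times. The total factor is at most $2$, and the last ensemble satisfies \eqref{eq:divisible} with $\sigma=n^{-2}$.
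\end{proof}

\subsection{Delocalization}

For $p\in\mathcal U_J$, let $b_J(p)$ be the maximum of $|v_j|$ over $j\notin J$ and unit vectors $v\in S_J(p)$. The random set
\[
\mathcal B_J=\{p\in\mathcal U_J:\ b_J(p)>n^{-1/2+\epsilon}\}
\]
is open. We show that divisors rarely lie in it, however small the support of $\psi$ is.

\begin{lemma}\label{lem:deloc}
If $X$ is admissible, then $\E F_{\psi\mathbf 1_{\mathcal B_J}}\le\Err(\psi)$.
\end{lemma}

\begin{proof}
Take $\psi\in C_c(\mathcal P_k)$. Since $\mathcal B_J$ is open, Lemma \ref{lem:count} and Fatou's lemma bound the left side by $\liminf_{\eta\to0}\E\int\psi\mathbf 1_{\mathcal B_J}\Phi_\eta(p,\chi)\,dp$.

Let $\ell$ be a large constant. For $j\notin J$ and a set $I$ of $\ell$ other indices outside $J$ in the block of $j$, let $\mathcal B_{j,I}$ be the set of $p\in\mathcal U_J$ such that some $v\in S_J(p)$ has $\|v_I\|<n^{-\epsilon/2}|v_j|$. A unit vector has at most $n/4$ coordinates larger than $2/\sqrt n$. So each $p\in\mathcal B_J$ lies in $\mathcal B_{j,I}$ for some $j$ and a positive proportion of the sets $I$. At the cost of a factor $Cn$, it is enough to bound
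\begin{equation}\label{eq:jI}
\E\int\psi(p)\mathbf 1_{\mathcal B_{j,I}}(p)\Phi_\eta(p,\chi)\,dp
\end{equation}
for fixed $j$ and $I$.

Put $H=I\cup\{j\}$, $J'=J\cup H$ and $\Sigma=\Sigma_{J'}$. For $p\in\mathcal U_{J'}$, we have $p\in\mathcal U_J$ exactly when $\Sigma_{HH}$ is invertible modulo $q$. In that case the rows $H$ of the matrix $V(t)$ attached to $J$ form $-\Sigma_{HH}^{-1}\Sigma_{HJ}$. By \eqref{eq:schur}, the integrand of \eqref{eq:jI} is thus a function of $\Sigma\bmod q$ and of the principal submatrix outside $J'$.

By (b), Proposition \ref{prop:good} and \eqref{eq:dom}, we may replace the rows $J'$ by Gaussian rows with a large constant variance. This costs a constant factor and an additive error $e^{-cn}\|\psi\|_\infty$. The new ensemble is admissible, and $\Sigma^T$ is the Schur complement for its transpose. So in the same way we may then replace the columns $J'$ by Gaussian columns with another constant variance.

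The resulting law is invariant under conjugation by the unitary group of $\F^H$. Such a conjugation fixes $\chi$ and $\mathcal U_J$, and rotates the projection of $S_J(p)$ to $\F^H$. This projection has dimension at most $d=m|J|$. A random rotation brings it within distance $n^{-\epsilon/2}$ of $e_j$ with probability at most $Cn^{-\epsilon(\ell+1-d)/2}$. We may therefore replace the indicator in \eqref{eq:jI} by this number. Now let $\eta\to0$, apply Proposition \ref{prop:apriori}, and take $\ell$ large in terms of $\epsilon$, $d$, $D$ and $C_0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:der}}

Let $J$ be the set of rows that occur in $\alpha$, and let $A=Y_{JJ}$. Lemma \ref{lem:deloc} says nothing about the coordinates in $J$, so the entries of $A$ need separate treatment. We absorb them by a change of variables.

Let $\vartheta(A)$ be a smooth cutoff which equals $1$ for $\|A\|\le c_2$ and vanishes for $\|A\|\ge2c_2$, where $c_2$ is small. Gaussian integration by parts in $\delta G$ and the Cauchy--Schwarz inequality give
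\[
\big|\E\,\partial^\alpha\big(F_\psi(1-\vartheta\mathbf 1_{\mathcal G_J})\big)\big|\le C\delta^{-|\alpha|}n^ke^{-cn}\|\psi\|_\infty .
\]
This is at most $\Err(\psi)$ for small $\kappa$. So we condition on rows outside $J$ for which $\mathcal G_J$ holds, and study $\vartheta F_\psi$.

For $\|A\|\le2c_2$, the zeros of $\chi$ in $\{\tau<|z|<1/\tau\}$ are almost surely the zeros there of the rational function $f$ defined by
\[
f(t^M)=\frac{\det(t-Y)}{\det(t-Y')\det(t-A)}.
\]
The right side is a function of $t^M$ because of the block structure. Fix $p\in\mathcal U_J$, and define the linear map $y:S_J(p)\to\F^J$ by $yv=X_{JJ^c}v_{J^c}$. It ranges over the maps that permute the blocks as $Y$ does. It is independent of $A$, and its density $h$ is a product of densities from Lemma \ref{lem:dens}. We have $\Sigma_J(t)\equiv t-A-n^{-1/2}yV(t)$ and $tV(t)\equiv TV(t)$ modulo $q$. Expanding $(t-A)^{-1}$ in a geometric series gives
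\[
f(t^M)\equiv\det\big(I-n^{-1/2}t^{-1}\tilde yV(t)\big)\pmod q,\qquad \tilde y=\sum_{i\ge0}A^iyT^{-i}.
\]
The series converges by Lemma \ref{lem:T}, and $\tilde y$ lies in the same space as $y$. So $f\bmod p^2$ is a function of $\tilde y$ alone, and $y=\mathcal M_A\tilde y:=\tilde y-A\tilde yT^{-1}$.

Now shift the entries by $s$. This replaces $A$ by $A_s=A+n^{-1/2}s_{JJ}$. It replaces $y$ by $y+y_s$, where $y_s$ is linear in $s$ and $\|y_s\|\le Cb_J(p)\|s\|$. Given $A$, the law of the new $\tilde y$, weighted by the cutoff, has density
\[
\vartheta(A_s)\,h(\mathcal M_{A_s}\tilde y-y_s)\,|{\det}_\R\mathcal M_{A_s}|.
\]
Its derivative $\partial_s^\alpha$ at $s=0$ vanishes for $\|A\|>2c_2$, and otherwise is bounded by
\begin{equation}\label{eq:derdens}
C\big(n^{-1/2}+b_J(p)\big)^{|\alpha|}(1+\|y\|)^{|\alpha|}\sum_{i\le|\alpha|}\|\nabla^ih(y)\|\,|{\det}_\R\mathcal M_A|,\qquad y=\mathcal M_A\tilde y .
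\end{equation}

Let $\E'$ refer to the admissible ensemble in which the entries of $X_{JJ^c}$ are replaced by Gaussians with a large constant variance. On $\mathcal G_J$ the dimension of $S_J(p)$ is constant, so $b_J$ is continuous. On the open set $\{b_J<2n^{-1/2+\epsilon}\}$ we estimate \eqref{eq:derdens} by \eqref{eq:rel}, and on $\mathcal B_J$ we estimate it by \eqref{eq:dom}. Apply Lemma \ref{lem:count}(ii) to $\psi\mathbf 1_{\mathcal U_J\setminus\mathcal B_J}$ and to $\psi\mathbf 1_{\mathcal B_J}$, and then average over the rows outside $J$. We obtain
\[
|\E\,\partial^\alpha F_\psi|\le n^{-|\alpha|/2+C\epsilon}\E F_\psi+n^{C\epsilon-D}\E'F_\psi+C\E'F_{\psi\mathbf 1_{\mathcal B_J}}+\Err(\psi).
\]
Since $\epsilon$ and $D$ are arbitrary, Proposition \ref{prop:apriori} and Lemma \ref{lem:deloc} complete the proof. \qed

\section{Two Moment Universality}\label{sec:two}

\subsection{Swapping Entries}

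Write $F=F_\psi$. The notations $u\prec n^{-a}$ and $u=O_\prec(n^{-a})$ mean that $|u|\le n^{-a+\epsilon}\E F+\Err(\psi)$. Thus Proposition \ref{prop:der} says that $\E\,\partial^\alpha F\prec n^{-|\alpha|/2}$.

\begin{lemma}\label{lem:taylor}
Let $X$ be admissible. Let $\xi$ list the real coordinates of a bounded number of entries of $X^\circ$, and let $\E_0$ refer to the ensemble in which these entries of $X^\circ$ are zero. For bounded multi-indices $\alpha,\alpha'$ and a sufficiently large constant $\ell$,
\[
\E[\xi^{\alpha'}\partial^\alpha F]=\sum_{|\gamma|<\ell}\frac{\E\xi^{\alpha'+\gamma}}{\gamma!}\,\E_0\,\partial^\alpha\partial_\xi^\gamma F+O(\Err(\psi)).
\]
In particular, $\E F=(1+o(1))\E_0F+O(\Err(\psi))$.
\end{lemma}

\begin{proof}
Let $H(\xi)$ be the conditional expectation of $\partial^\alpha F$ given $\xi$, and apply Taylor's formula at $\xi=0$. The remainder is a combination of averages over $u\in[0,1]$ of $\E[\xi^{\alpha'+\gamma}(\partial^\gamma H)(u\xi)]$ with $|\gamma|=\ell$. A monomial times a subgaussian law is a linear combination, with bounded coefficients, of two laws with bounded subgaussian constants. Applying this to each entry, we write the remainder in terms of derivatives of order at least $\ell$ in admissible ensembles. By Propositions \ref{prop:der} and \ref{prop:apriori}, it is $O(\Err(\psi))$ for large $\ell$. The last claim follows from Proposition \ref{prop:der} for $\E_0$.
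\end{proof}

We record two consequences.

\begin{itemize}
\item[(R1)] Changing the law of one entry, while keeping its moments of order less than $j$, changes $\E\,\partial^\alpha F$ by $O_\prec(n^{-(|\alpha|+j)/2})$. The mixed second difference under two such changes, in different entries, is $O_\prec(n^{-(|\alpha|+2j)/2})$.
\item[(R2)] Suppose that the factors are iid, and make a bounded number of rows and columns of $X^\circ$ standard Gaussian. This changes $\E F$ by $o(\E F)+O(\Err(\psi))$, and it changes $\E\,\partial^\alpha F$ by $O_\prec(n^{-(|\alpha|+1)/2})$.
\end{itemize}

For (R2), make each of the $O(n)$ entries Gaussian independently with probability $s$. These ensembles are admissible. Differentiate in $s$, and use (R1) with $j=3$ and Gronwall's inequality. By (R2) and Lemma \ref{lem:taylor}, the symbol $\prec$ has the same meaning for all the modified ensembles in the next proof.

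Let $\partial_{ai}$ and $\bar\partial_{ai}$ be the Wirtinger derivatives in the entry $(a,i)$. If $\F=\R$, both denote the ordinary derivative. With $a,b$ running over the rows and $i,j$ over the columns of the first factor, put
\[
\mathcal D_1=\sum_{a,b,i,j}X_{ai}X_{bj}\,\partial_{ai}\partial_{bj},\qquad \mathcal D_2=\sum_{a,b,i,j}X_{bi}X_{aj}\,\partial_{ai}\partial_{bj}.
\]

\begin{proposition}\label{prop:flow}
Let $\mu_0,\mu_1$ be atom distributions whose fourth order moments differ by at most $m_4$. Let the first factor of $X^\circ$ have iid entries with law $(1-s)\mu_0+s\mu_1$, and let the other factors be iid random matrices. Then $\E\mathcal D_1F\prec n^2$, $\E\mathcal D_2F\prec n^2$, and
\[
\Big|\frac d{ds}\E F\Big|\le\frac{Cm_4}{n^2}\big(|\E\mathcal D_1F|+|\E\mathcal D_2F|\big)+O_\prec(n^{-1/2}).
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:taylor}, and by (R1) with $j=2$,
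\begin{equation}\label{eq:lind}
\frac d{ds}\E F=\sum_{a,i}\ \sum_{|\gamma|\in\{3,4\}}\frac{\int\xi^\gamma\,d(\mu_1-\mu_0)}{\gamma!}\,\E\,\partial^\gamma_{ai}F+O_\prec(n^{-1/2}),
\end{equation}
where $\partial_{ai}^\gamma$ acts on the real coordinates of the entry $(a,i)$. We regard $a$ and $i$ as elements of $[N]$. Terms with $a=i$ occur only for $M=1$, and they contribute $O_\prec(n^{-1/2})$. From now on $a\ne i$.

\emph{Step 1: Third derivatives.} We show that $\E\,\partial_{ai}^\gamma F\prec n^{-5/2}$ if $|\gamma|=3$. By (R1) we may set the entry $(a,i)$ of $X^\circ$ to zero, and also the entry $(i,a)$ if there is one. Make each remaining entry in row or column $a$ Gaussian with probability $s_1$, and each remaining entry in row or column $i$ Gaussian with probability $s_2$. Let $u(s_1,s_2)$ be the resulting value of $\E\,\partial_{ai}^\gamma F$.

If $s_1=1$, conjugation by the sign change of coordinate $a$ preserves the law and $F$, and it reverses a shift of the entry $(a,i)$. So $u(1,s_2)=0$, and likewise $u(s_1,1)=0$. Hence $u(0,0)$ is the integral of $\partial_{s_1}\partial_{s_2}u$ over the unit square. This derivative is a sum of $O(n^2)$ mixed differences, each of which is $O_\prec(n^{-9/2})$ by (R1).

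\emph{Step 2: Fourth derivatives.} Choose another row $b$ and column $j$ of the first factor, with $a,b,i,j$ distinct, and put
\[
u_1=\E\,\partial_{ai}\partial_{bj}\bar\partial_{ai}\bar\partial_{bj}F,\qquad u_2=\E\,\partial_{ai}\partial_{bj}\bar\partial_{bi}\bar\partial_{aj}F .
\]
By exchangeability these numbers do not depend on the indices. Make the rows and columns $a,b,i,j$ Gaussian. By (R2) this changes all fourth derivatives by $O_\prec(n^{-5/2})$.

For a matrix $Z$ supported on $\{a,b\}\times\{i,j\}$, let $\mathcal Q(Z)$ be the fourth derivative of $\E F(X+tZ)$ at the real point $t=0$ in the new ensemble. Conjugation invariance gives $\mathcal Q(UZU')=\mathcal Q(Z)$ for all $2\times2$ unitary matrices $U,U'$ over $\F$. So the quartic form $\mathcal Q$ is a symmetric function of the squared singular values:
\[
\mathcal Q(Z)=\kappa_1(\tr ZZ^*)^2+\kappa_2\tr(ZZ^*ZZ^*).
\]
The monomial $|Z_{ai}Z_{bj}|^2$ occurs only in the first term, and $Z_{ai}Z_{bj}\bar Z_{bi}\bar Z_{aj}$ only in the second. So $\kappa_1,\kappa_2$ are constant multiples of the new values of $u_1,u_2$. Returning to the original ensemble, we get
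\[
|\E\,\partial_{ai}^\gamma F|\le C(|u_1|+|u_2|)+O_\prec(n^{-5/2})\qquad(|\gamma|=4).
\]

\emph{Step 3: Resummation.} In the coefficients of $\mathcal D_1$ and $\mathcal D_2$ we may replace $X$ by $X^\circ$, since integration by parts in $\delta G$ produces a factor $\delta^2$. If $a,b,i,j$ are distinct, Lemma \ref{lem:taylor} gives
\[
\E[X_{bi}X_{aj}\partial_{ai}\partial_{bj}F]=u_2+O_\prec(n^{-5/2}).
\]
Here we use $\E\xi=0$, $\E|\xi|^2=1$, and $\E\xi^2=0$ if $\F=\C$. There are $O(n^3)$ terms in which some indices coincide. Each is $O_\prec(n^{-2})$, except for the $n^2$ terms in which the two entries coincide, which are $O_\prec(n^{-1})$. Thus $\E\mathcal D_2F=n^4u_2+O_\prec(n^{3/2})$, and in the same way $\E\mathcal D_1F=n^4u_1+O_\prec(n^{3/2})$. Since $u_1,u_2\prec n^{-2}$, the proposition follows from \eqref{eq:lind} and the three steps.
\end{proof}

\begin{corollary}\label{cor:divisible}
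Let the factors of $X^\circ$ be iid random matrices, and let $\sigma^2=n^{-\epsilon}$ with $0<\epsilon<1/2$. Let $\tilde\E$ refer to the ensemble in which the atom variable $\xi$ of the first factor is replaced by $\sqrt{1-\sigma^2}\,\xi+\sigma g$, with $g$ an independent standard Gaussian. Then
\[
|\E F_\psi-\tilde\E F_\psi|\le n^{-\epsilon/2}\,\tilde\E F_\psi+\Err(\psi).
\]
\end{corollary}

\begin{proof}
Here $m_4=O(\sigma^2)$, so $\frac d{ds}\E F\prec\sigma^2$. Apply Gronwall's inequality.
\end{proof}

\subsection{Smooth Statistics}

We need the following case of the local law. It is due to Nemish \cite{Nem}, and for $M=1$ to Bourgade, Yau and Yin \cite{BYY,Yin}.

\begin{theorem}\label{thm:local}
Let $f\ge0$ be a fixed smooth function with compact support, and let $\epsilon>0$. For a product of iid random matrices and $z\in\Omega_\tau$, we have $\sum_jf(\sqrt n(\lambda_j-z))\le n^\epsilon$ with overwhelming probability. This is uniform in $z$ and in the $K$-subgaussian atom distributions.
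\end{theorem}

The term $\delta G$ only changes the normalization by an exponentially small amount. Apply the theorem on a grid in $\Omega_{\tau/2}$ and sum over the grid. With overwhelming probability,
\begin{equation}\label{eq:noncl}
\sum_j\big(|\lambda_j-z|+n^{-1/2}\big)^{-2}\le n^{1+\epsilon}\qquad\text{for all }z\in\Omega_\tau .
\end{equation}
This implies that $O(n^\epsilon)$ eigenvalues lie within $O(n^{-1/2})$ of $z$. By the Cauchy--Schwarz inequality, it also implies the same bound with the exponent $-1$ in place of $-2$.

\begin{proposition}\label{prop:smooth}
Fix $d\ge1$, and let $n^{-3/5}\le\rho\le n^{-1/2}$. Let $\varphi_1,\dots,\varphi_d\ge0$ be smooth functions supported in discs of radius $\rho$ in $\Omega_\tau$, with $\|\nabla^j\varphi_i\|_\infty\le C\rho^{-j}$ for $0\le j\le2$. Put $F=\prod_{i\le d}\sum_j\varphi_i(\lambda_j)$. Then the values of $\E F$ for any two ensembles $X^\circ+\delta G$ with iid factors differ by at most $n^{-1/3}$.
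\end{proposition}

\begin{proof}
Group the $d$-tuples of eigenvalues by the least divisor of $\chi$ over $\F$ which vanishes on them. This writes $F$ as a sum of statistics $F_\psi$ of degrees at most $2d$, with bounded $\psi\ge0$. So Proposition \ref{prop:flow} applies to $F$. By cyclic symmetry we can change the factors one at a time. If $\F=\C$, we change the real and imaginary parts one after the other, so that all the mixtures are atom distributions and Theorem \ref{thm:local} applies. Since $\E F\le n^{C\epsilon}$, it suffices to show that
\begin{equation}\label{eq:goal}
|\E\mathcal D_1F|+|\E\mathcal D_2F|\le n^{C\epsilon}(\rho^{-2}+n\rho^{-1}).
\end{equation}
Indeed, the right side is $O(n^{8/5+C\epsilon})$.

Let $\Psi$ be a smooth symmetric function of the eigenvalues. If $\F=\C$, put $d_i=\partial/\partial\lambda_i$. If $\F=\R$, put $d_i=\partial/\partial\lambda_i+\partial/\partial\bar\lambda_{i'}$, where $\lambda_{i'}=\bar\lambda_i$. At a matrix with simple spectrum,
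\begin{equation}\label{eq:radial}
\mathcal D_1\Psi=\sum_{i,j}\lambda_i\lambda_jd_id_j\Psi,\qquad
\mathcal D_2\Psi=\sum_i\lambda_i^2d_i^2\Psi+\sum_{i\ne j}\lambda_i\lambda_j\frac{d_i\Psi-d_j\Psi}{\lambda_i-\lambda_j}.
\end{equation}
The first operator is the second derivative along $(1+t)P$. The second is the sum over $a,b$ of the derivatives $\partial_s\partial_t$ along $(I+sE_{ab}+tE_{ba})P$, where $E_{ab}$ are the matrix units. The tensor $\sum E_{ab}\otimes E_{ba}$ is invariant under all complex similarities, and simple eigenvalues are holomorphic in $P$. So we may take $P$ diagonal. For $a=b$, the eigenvalue $\lambda_a$ is then multiplied by $1+s+t$. For $a\ne b$, the eigenvalues $\lambda_a,\lambda_b$ move by $\pm st\lambda_a\lambda_b/(\lambda_a-\lambda_b)$ to leading order. This proves \eqref{eq:radial}.

For $\Psi=F$, the derivative $d_i$ gives zero unless $\lambda_i$ lies in one of the discs or their conjugates. On the event \eqref{eq:noncl}, the second derivatives are at most $n^{C\epsilon}\rho^{-2}$, and the difference quotients are at most $n^{C\epsilon}\min(\rho^{-2},\rho^{-1}|\lambda_i-\lambda_j|^{-1})$. Off this event, the right sides of \eqref{eq:radial} are at most $n^C\|P\|^2$. So their expectations obey \eqref{eq:goal}.

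It remains to check that the distributions $\mathcal D_1F$ and $\mathcal D_2F$ have no singular part on the matrices with a multiple eigenvalue. For $0<\eta\le1$, approximate $\sum_j\varphi(\lambda_j)$ by the smooth function of the entries
\[
\Psi_\eta[\varphi]=\frac1{4\pi}\int\Delta\varphi(z)\log(|\chi(z)|^2+\eta)\,d^2z .
\]
Write $\partial_i=\partial/\partial\lambda_i$ and $a=|\chi|^2/(|\chi|^2+\eta)$. For $i\ne j$,
\begin{gather*}
\partial_i\Psi_\eta=-\frac1{4\pi}\int\frac{a\,\Delta\varphi}{z-\lambda_i}\,d^2z,\qquad
\partial_i\partial_j\Psi_\eta=\frac1{4\pi}\int\frac{a(1-a)\Delta\varphi}{(z-\lambda_i)(z-\lambda_j)}\,d^2z,\\
\frac{\partial_i\Psi_\eta-\partial_j\Psi_\eta}{\lambda_i-\lambda_j}=-\frac1{4\pi}\int\frac{a\,\Delta\varphi}{(z-\lambda_i)(z-\lambda_j)}\,d^2z,
\end{gather*}
and similarly for conjugate derivatives. Second derivatives in a single $\lambda_i$ reduce to these by the identity $\sum_j\partial_j\Psi_\eta[\varphi]=\Psi_\eta[\partial\varphi]$ and its conjugate.

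For fixed $n$, all these expressions converge as $\eta\to0$ to the corresponding ones for $\sum_j\varphi(\lambda_j)$. They are bounded by a constant times $1+\max_{i\ne j}\log^+|\lambda_i-\lambda_j|^{-1}$. This variable has all moments, since the discriminant is a nonzero polynomial in the entries and $X$ has a Schwartz density. Apply \eqref{eq:radial} to $\prod_i\Psi_\eta[\varphi_i]$ and use dominated convergence, after moving the derivatives on the left side onto the density.
\end{proof}

\section{Gaussian Divisible Products}\label{sec:div}

A \emph{cell} is a cube $\mathcal N$ of side $c_3n^{-1/2}$ in the real coordinates of the configuration space, consisting of configurations in $\Omega_\tau$. Here $c_3$ is a small constant. Cells may meet the diagonals, and for $\F=\R$ they may reach down to the real axis. Let $\pi_{\mathcal N}$ be the probability measure on $\mathcal N$ proportional to $\Van(\lambda)^\beta d\lambda$. Its density is comparable to $\wt$ on $\mathcal N$.

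\begin{proposition}\label{prop:reg}
Let the factors of $X^\circ$ be iid random matrices, and suppose that \eqref{eq:divisible} holds with $\sigma^2\ge n^{-\epsilon}$. On each cell the correlation measure equals $H\pi_{\mathcal N}+\mu$, where $H\ge0$ and
\[
\|H\|_\infty+n^{-1/2}\Lip(H)\le n^{C_1\epsilon},\qquad 0\le\mu(\varphi)\le n^{-1}\pi_{\mathcal N}(\varphi)+e^{-cn}\|\varphi\|_\infty
\]
for all $\varphi\ge0$. The constant $C_1$ depends only on $k$.
\end{proposition}

\begin{proof}
\emph{Step 1: Fibers.} We use the density \eqref{eq:g} and put $\Theta$ in Schur form over $\F$. The diagonal blocks are the eigenvalues, except that for $\F=\R$ a pair $x\pm\sqrt{-1}y$ gives a block
\[
\begin{pmatrix}x&u\\-v&x\end{pmatrix},\qquad u,v=y+s\pm\sqrt{s^2+2ys},\qquad s\ge0 .
\]
Thus $uv=y^2$ and $u\ge y\ge v$. Let $\zeta$ collect the conjugating matrix, the entries above the diagonal blocks, and the numbers $s$. The Jacobian of the real Schur form \cite{Ede} contains a factor $(u-v)\,du\,dv=4y\,dy\,ds$ for each pair. So for both fields $d\Theta=\Van(\lambda)^\beta d\lambda\,d\zeta$, for a suitable measure $d\zeta$. The correlation measure is therefore
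\[
\Big(\int h_{\omega,\zeta}(\lambda)\,d\omega\,d\zeta\Big)\Van(\lambda)^\beta d\lambda,\qquad h_{\omega,\zeta}(\lambda)=g_\omega(\Theta(\lambda,\zeta)).
\]

Put $L=n^\epsilon$. Call the fiber $(\omega,\zeta)$ \emph{tame} if $n^{-1/2}\Lip(h_{\omega,\zeta})\le L^4\sup h_{\omega,\zeta}$ on $\mathcal N$. Let $H\pi_{\mathcal N}$ be the contribution of the tame fibers, and $\mu$ that of the others. On a tame fiber, $h_{\omega,\zeta}$ is at least half its supremum on a subcube of relative side $cL^{-4}$. So $\sup h_{\omega,\zeta}\le L^C\pi_{\mathcal N}(h_{\omega,\zeta})$. Integrating over the tame fibers gives
\[
\|H\|_\infty+n^{-1/2}\Lip(H)\le L^C\pi_{\mathcal N}(H).
\]
By \eqref{eq:noncl}, $\pi_{\mathcal N}(H)\le CL^k$. This proves the bound on $H$.

Call $(\omega,\Theta)$ \emph{typical} if it is regular, the eigenvalues of $P_\perp$ satisfy \eqref{eq:noncl}, and $g_\omega(\Theta)>n^{-k-2}\int g_\omega$. The contribution of the other pairs obeys the bound claimed for $\mu$. Indeed, those that are not regular have exponentially small mass. The $\omega$ that violate \eqref{eq:noncl} have mass $O(n^{-D})$ for every $D$, so by \eqref{eq:sup} and \eqref{eq:push} they contribute $O(n^{-2})\,dp$. By \eqref{eq:push}, so do the pairs that violate the last condition. It remains to show that a fiber with a typical point over $\mathcal N$ is tame.

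\emph{Step 2: The density near a typical point.} Let $(\omega,\Theta)$ be typical, and let $\rho=c_4n^{-1/2}$ with $c_4$ small. Consider the box of matrices $\Theta'$ obtained by changing only the diagonal blocks of the Schur form. Each real coordinate of a $1\times1$ block moves by at most $\rho$. In a $2\times2$ block, $x$ and $u$ move by at most $\rho$, and $v$ moves by at most $\rho(y+\rho)/(u+\rho)$. Rescale this box to a cube $[-1,1]^{d}$ centered at $\Theta$.

For an eigenvalue $z$ of $P_\perp$, let $d_z$ be its distance to the spectrum of $\Theta$. Write
\[
g_\omega=e^\Psi|Q|^\beta,\qquad Q(\Theta')=\prod_{d_z\le n^{-1/2}}p_{\Theta'}(z).
\]
By \eqref{eq:noncl}, $Q$ has degree $O(L)$. We claim that the Hessian of $\Psi$ on the cube is $O(L)$. The quadratic term in \eqref{eq:g} contributes $O(n\rho^2/\sigma^2)=O(L)$.

For $d_z>n^{-1/2}$, consider the ratio of the characteristic polynomials at $z$ of a moved block and of the original block. It has the form $1+e_z$, where $e_z$ is a quadratic polynomial on the cube with no constant term. The linear coefficients of $e_z$ are $O(\rho/d_z)$, and its quadratic coefficients are $O(\rho^2/d_z^2)$. For a $2\times2$ block this follows from
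\[
|(z-x)^2+y^2|\ge d_z\max(d_z,y,|z-x|),
\]
because the linear change of $uv$ is $O(\rho(y+\rho))$. For small $c_4$ we have $|e_z|\le1/2$, so $\log|1+e_z|$ has Hessian $O(\rho^2/d_z^2)$. These terms sum to $O(L)$ by \eqref{eq:noncl}, which proves the claim.

Let $a=\|\nabla\Psi(0)\|$. Consider the points at distance between $1/2$ and $1$ from the center in the direction of this gradient. At all of them $\Psi\ge\Psi(0)+a/2-CL$. By Chebyshev's bound on the growth of polynomials, $|Q|\ge e^{-CL}|Q(0)|$ at one of them. On the other hand, \eqref{eq:sup} and typicality give $g_\omega\le n^Cg_\omega(\Theta)$ on the whole box. Hence $a=O(L)$, and $\Psi$ is $O(L)$-Lipschitz on the cube.

\emph{Step 3: Restriction to the fiber.} When $y$ varies with $s$ fixed, we have $1\le\partial u/\partial y\le2$ and
\[
0\le\frac{\partial v}{\partial y}\le\min\Big(1,\frac ys\Big)\le\frac{4y}u\le\frac{4(y+\rho)}{u+\rho}.
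\]
So if $c_3$ is small compared with $c_4$, the map $\lambda\mapsto\Theta(\lambda,\zeta)$ sends $\mathcal N$ into the box, and it is $O(\sqrt n)$-Lipschitz in the rescaled coordinates. Along the fiber, $Q$ is a polynomial of degree $O(L)$ in the real coordinates of $\lambda$.

On a subcube of $\mathcal N$ of relative side $1/L$, the factor $e^\Psi$ varies by a bounded ratio. There Markov's inequality bounds the gradient of $Q$ by $C\sqrt nL^3$ times the maximum of $|Q|$ on the subcube. Thus $n^{-1/2}\Lip(h_{\omega,\zeta})\le CL^3\sup h_{\omega,\zeta}$, and the fiber is tame.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:llt}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We apply the preceding sections with a smaller $\tau$, so that the support of $\varphi$ is covered by polynomially many disjoint cells. In the first two steps every ensemble, including the Gaussian one, carries the term $\delta G$.

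\emph{Step 1: Gaussian divisible products.} Put $\theta=1/(10k(k+1))$, $w=n^{-\theta}$ and $\rho=wn^{-1/2}$. Let $\epsilon$ be small in terms of $k$, and let $\tilde\E$ be as in Corollary \ref{cor:divisible}. Fix a cell $\mathcal N$. Let $\tilde H$ and $H_G$ be the functions given by Proposition \ref{prop:reg} for $\tilde\E$ and $\E_G$.

Given $\lambda\in\mathcal N$, choose $\lambda'\in\mathcal N$ within $O(\rho)$ of $\lambda$ and at distance at least $3\rho$ from the boundary of $\mathcal N$, such that the points of $\hat\lambda'$ are $6\rho$-separated. For each coordinate $\lambda_i'$, let $0\le\varphi_i\le1$ be a smooth bump as in Proposition \ref{prop:smooth}, supported within $\rho$ of $\lambda_i'$ and equal to $1$ within $\rho/2$. Let $\varphi_\otimes$ be their tensor product on the configuration space, and let $F=\prod_i\sum_j\varphi_i(\lambda_j)$. Then
\[
\pi_{\mathcal N}(\varphi_\otimes)\ge cw^{k(k+1)}=cn^{-1/10}.
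\]

If $\F=\C$, then $F=\mathcal S_n[\varphi_\otimes]$. If $\F=\R$, then $F$ has further terms, in which a bump centered on the real axis is evaluated at a non-real eigenvalue. We bound these by Proposition \ref{prop:reg} for the other types of configuration, whose degrees are at most $2k$. In the integral of $\wt$, a real point in such a bump contributes a factor of order $w$. A conjugate pair contributes $O(w^3)$, and its additional repulsion factors are at most $1$. So the further terms have expectation at most $n^{C\epsilon}w^2\pi_{\mathcal N}(\varphi_\otimes)$, where $C$ depends only on $k$.

In both cases the Lipschitz bound on $\tilde H$ gives
\[
\tilde\E F=\big(\tilde H(\lambda)+O(n^{C\epsilon}w)\big)\pi_{\mathcal N}(\varphi_\otimes),
\]
and the same holds for $\E_G$ and $H_G$. By Proposition \ref{prop:smooth}, for small $\epsilon$,
\[
|\tilde H(\lambda)-H_G(\lambda)|\le n^{C\epsilon-\theta}+Cn^{1/10-1/3}\le n^{-\theta/2}.
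\]
Summing over the cells, we get, for every bounded Borel $\varphi\ge0$ with support as in the theorem,
\begin{equation}\label{eq:step1}
\big|\tilde\E\mathcal S_n[\varphi]-\E_G\mathcal S_n[\varphi]\big|\le Cn^{-\theta/2}\int\varphi\,\wt+e^{-cn}\|\varphi\|_\infty .
\end{equation}

\emph{Step 2: Removing the component of variance $n^{-\epsilon}$.} The Gaussian ensemble satisfies the hypothesis of Proposition \ref{prop:reg} for every exponent. So for every $\epsilon'>0$,
\begin{equation}\label{eq:gaussupper}
\E_G\mathcal S_n[\varphi]\le n^{\epsilon'}\int\varphi\,\wt+e^{-cn}\|\varphi\|_\infty .
\end{equation}
We have $\mathcal S_n[\varphi]=F_\psi$, where $\psi(p)$ is the sum of $\varphi$ over the configurations $\lambda$ for which $\hat\lambda$ lists the roots of $p$. Moreover $\|\psi\|_\infty\le C\|\varphi\|_\infty$ and $\int\psi\,dp\le C\int\varphi\,\wt$. Combine Corollary \ref{cor:divisible} with \eqref{eq:step1}, and with \eqref{eq:gaussupper} for $\epsilon'=\epsilon/4$. This gives \eqref{eq:main} for the ensembles with the term $\delta G$. Then \eqref{eq:upper} follows from \eqref{eq:gaussupper}.

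\emph{Step 3: Removing $\delta G$.} Let $Y,P,\chi$ refer to the original factors, and $Y_\delta,P_\delta,\chi_\delta$ to the factors with $\delta G$ added. All statements in this step hold with exponential probability. We have $\|Y-Y_\delta\|\le C\delta$. By Theorem \ref{thm:lsv} and Fubini's theorem, the points $t$ of a fixed annulus with $\sigma_1(Y-t)\le\delta^{1/2}$ form a set of exponentially small area. At all other points,
\[
\big|\log|\det(t-Y)|-\log|\det(t-Y_\delta)|\big|\le Cn\delta^{1/2}.
\]
Both logarithms have $L^2$ norm $O(n)$ on the annulus. Hence, for some $c_5>0$,
\[
\int_{\Omega_{\tau/4}}\big|\log|\chi|-\log|\chi_\delta|\big|\,d^2z\le e^{-3c_5n}.
\]

Put $\rho=e^{-c_5n}$. By Green's formula, a smooth bump on the scale $\rho$ centered in $\Omega_{\tau/3}$ has the same sum over the eigenvalues of $P$ and of $P_\delta$, up to $o(1)$. This is uniform in the center.

The eigenvalues of $P_\delta$ in $\Omega_{\tau/3}$ are $10\rho$-separated. Otherwise $\chi_\delta$ would have a divisor of degree between $2$ and $4$, with roots in $\Omega_{\tau/3}$ and discriminant $O(\rho^2)$. Such polynomials form a set of measure $O(\rho^c)$, so Proposition \ref{prop:apriori} excludes this.

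Testing with bumps now shows that each eigenvalue of either matrix in $\Omega_{\tau/2}$ has exactly one eigenvalue of the other within $2\rho$, counted with multiplicity. If $\F=\R$, this matching commutes with complex conjugation, so it preserves the real axis and the upper half plane. Therefore $\mathcal S_n[\varphi]$ changes by at most $Cn^k\rho\Lip(\varphi)$. The exceptional event contributes at most $n^ke^{-cn}\|\varphi\|_\infty$. The same argument applies to the Gaussian ensemble, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:llt}]
If $\F=\R$, we may assume that $z_0\in\C_+$, and we use configurations of $k$ non-real points. Let $R_n(u)$ be the $k$-point function of the rescaled eigenvalues for Gaussian factors. Let $R(u)$ be the determinant in the statement, and put $\Pi(u)=\prod_{i<j}|u_i-u_j|^2$. The functions $R_n$ are locally uniformly bounded and converge to $R$. For $\F=\C$ this is \cite[Theorem 1.1]{LW}; see also \cite{AB}. For $\F=\R$ the convergence is in \cite{BS} and the bound is in \cite{TV}.

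We need this convergence after division by $\Pi$. Locally uniformly,
\begin{equation}\label{eq:entire}
R_n(u)=(1+o(1))\,\Pi(u)\,e^{-\|u\|^2}\|\Psi_n(u)\|^2,
\end{equation}
where $\Psi_n$ is an entire function with values in a Hilbert space. For $\F=\C$ this follows from the Cauchy--Binet formula for the kernel of \cite{AB}, whose weight near $z_0$ is asymptotic to a constant times $e^{-nM|z|^{2/M}}$. For $\F=\R$, integrate \eqref{eq:g} with $Z=0$ and $\sigma=1$, using the eigenvalue density in \cite{Ede}. With $\lambda_i=x_i+\sqrt{-1}y_i$, the correlation function is a constant times
\[
\Van(\lambda)\prod_ie^{n(y_i^2-x_i^2)}\operatorname{erfc}(\sqrt{2n}\,y_i)\cdot\E\prod_i|\det(\lambda_i-P_\perp)|^2,
\]
where $P_\perp$ is Gaussian. Since $y_i\ge c$, this has the form \eqref{eq:entire}.

Apply the maximum principle on polydiscs whose distinguished boundaries avoid the diagonals. It shows that the $\Psi_n$ are locally uniformly bounded. So the functions $\|\Psi_n\|^2$ are equicontinuous, and $R_n/\Pi\to R/\Pi$ locally uniformly. The limit is continuous and positive, by the Cauchy--Binet formula. Thus on bounded sets $R_n=(1+o(1))R$, and $R$ is comparable to $\Pi$ and to the rescaled weight $\wt$.

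Now bound the indicator of $B_1\times\dots\times B_k$ above and below by Lipschitz functions, using the discs dilated by $1\pm1/n$. These dilations change $\int R$ by a factor $1+o(1)$, because $\Pi$ is a polynomial of bounded degree. If all the radii are at least $e^{-c'n}$, then $\int R\ge ce^{-k(k+1)c'n}$, and the Lipschitz constants are at most $n^2e^{c'n}$. For small $c'$ both error terms in \eqref{eq:main} are $o(\int R)$. This proves the first claim.

Let $Z_\rho$ be the number of $j$ with $|w_j|<\rho$. As $u\to0$ we have $R(u)\sim\pi^{-k}\Pi(u)/\prod_{j<k}j!$. Orthogonality of the monomials on a disc gives
\[
\E\binom{Z_\rho}k=(1+o(1))\prod_{j=1}^k\frac{\rho^{2j}}{j!}.
\]
The same formula for $k+1$ is of smaller order. The second claim follows from the Bonferroni inequalities
\[
\E\binom{Z_\rho}k-k\,\E\binom{Z_\rho}{k+1}\le\Prob\{Z_\rho\ge k\}\le\E\binom{Z_\rho}k .\qedhere
\]
\end{proof}

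\end{document}
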